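\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}

\title[Rapid Decay and Conical Geodesic Bicombings]{Rapid Decay for Spaces with Conical Geodesic Bicombings and No Euclidean Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let a group act properly and cocompactly on a proper metric space, preserving a conical geodesic bicombing. We prove that the group has the rapid decay property if the space contains no isometric copy of the Euclidean plane. Normed flats of any dimension are allowed, as long as they have no Euclidean two-dimensional subspace.

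This applies to all proper injective metric spaces and to convex complexes with polyhedral norms. A version for non-cocompact actions also covers cocompact lattices in semisimple Lie groups.

The proof rests on a rigidity theorem, saying that such spaces admit no small rotations at large scales. From it we deduce that operator norms can be localized with linear control.
\end{abstract}

\maketitle


\section{Introduction}

A \emph{conical geodesic bicombing} on a metric space $X$ assigns to all $x,y \in X$ a constant speed geodesic $\sigma_{xy} \colon [0,1] \to X$ from $x$ to $y$ such that $\sigma_{yx}(t)=\sigma_{xy}(1-t)$ and
\begin{equation}\label{eq:conical}
d(\sigma_{xy}(t),\sigma_{x'y'}(t)) \leq (1-t)\,d(x,x')+t\,d(y,y').
\end{equation}
Note that we include reversibility in the definition. This weak form of non-positive curvature, studied by D.~Descombes and U.~Lang \cite{DL}, is shared by CAT(0) spaces, normed spaces and injective metric spaces. By the Cartan-Hadamard Theorem of B.~Miesch \cite{Mie}, it also holds for the universal cover of any complete length space with a reversible, convex local geodesic bicombing. One would like to know which properties of hyperbolic groups persist for groups acting on such spaces.

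Here we consider a basic analytic property. A group $G$ has \emph{rapid decay} with respect to a length function $|\cdot|$ if there are constants $C,D$ such that
$$\|\lambda(f)\| \leq C(1+r)^D \|f\|_2$$
for every finitely supported function $f$ on $G$ that vanishes outside $\{|g| \leq r\}$. Here $\lambda$ is the left regular representation. If no length is specified, we mean word length.

Rapid decay was discovered by U.~Haagerup for free groups \cite{Haa}. It is known for hyperbolic groups \cite{Jol,Har}, cocompactly cubulated groups \cite{CR} and mapping class groups \cite{BM}. A.~Valette conjectured it for cocompact lattices in semisimple groups, and some cases of higher rank were settled in \cite{RRS,Laf,Cha}. Very recently, Q.~Ma, S.~Tiwari and G.~Yu \cite{MTY} obtained the inequality with the factor $\exp(Cr\sqrt{\log\log r/\log r})$ in place of a polynomial, for cocompact lattices and for CAT(0) groups of finite asymptotic Assouad-Nagata dimension.

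We call $X$ \emph{cocompact} if its isometry group acts cocompactly. An isometric action of $G$ on $X$ is \emph{uniformly proper} if, for every $r$, the cardinality of
$$G_r(p) := \{ g \in G : d(p,gp) \leq r \}$$
is bounded independently of $p \in X$. Our main result is the following.

\begin{Thm}\label{thm:rd}
Let $X$ be a proper, cocompact metric space with a conical geodesic bicombing $\sigma$, and suppose that the Euclidean plane does not embed isometrically into $X$. Then every group $G$ acting uniformly properly on $X$ by isometries that preserve $\sigma$ has rapid decay with respect to $|g|=d(o,go)$, for any $o \in X$. In particular, $G$ has rapid decay if the action is proper and cocompact.
\end{Thm}

If one excludes all normed planes, one is in the realm of hyperbolic groups. Theorem~\ref{thm:rd} says that it is enough to exclude a single one. There is no assumption on the dimension or the local structure of $X$. We call a norm \emph{nowhere Euclidean} if it has no Euclidean two-dimensional subspace. Polyhedral norms are examples.

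\begin{Cor}\label{cor:examples}
The following groups have rapid decay:
\begin{enumerate}[(i)]
\item groups acting properly and cocompactly on a proper metric space $X$ and preserving a conical geodesic bicombing, where $X$ is a countable union of sets that embed isometrically into finite-dimensional, nowhere Euclidean normed spaces;
\item groups acting properly and cocompactly on a proper injective metric space;
\item cocompact lattices in connected semisimple real Lie groups with finite center.
\end{enumerate}
\end{Cor}

Part (i) includes convex complexes whose cells carry polyhedral norms and are locally isometrically embedded. Part (ii) includes all Helly groups \cite{CCGHO}, and hence Garside groups of finite type and Artin groups of type FC \cite{HO}. Part (iii) is the real case of Valette's conjecture.

We do not know whether the assumption on Euclidean planes can be removed. In particular, we do not prove rapid decay for all CAT(0) groups. For a CAT(0) space with flats, one first has to pass to another metric, as we do for (iii).

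The geometric statement behind Theorem~\ref{thm:rd} is a linearly controlled form of the operator norm localization of X.~Chen, R.~Tessera, X.~Wang and G.~Yu \cite{CTWY}. In \cite{MTY}, such an estimate comes from the assumption of finite Assouad-Nagata dimension. We derive it from convexity.

\begin{Thm}\label{thm:localization}
Let $X$ be as in Theorem~\ref{thm:rd}. Then there are $b,c>0$ with the following property. Let $r \geq 1$, let $V \subset X$ be finite and let $A$ be a symmetric non-negative matrix indexed by $V$, with $A(v,v')=0$ whenever $d(v,v')>r$. Then the restriction of $A$ to some ball of radius $br$ has operator norm at least $c\|A\|$.
\end{Thm}

Both theorems depend on a rigidity result, Theorem~\ref{thm:rotations}. Roughly, it says that in an asymptotic cone of $X$, a bounded orbit of an affine isometry $g$ through $y$ has diameter at most $C\,d(y,gy)$. Rotations of a Euclidean disk by small angles violate this, and they turn out to be the only obstruction. This is a non-smooth relative of two facts from Finsler geometry: Busemann convex Finsler metrics are Berwald \cite{IL}, and a Berwald norm is invariant under holonomy \cite{Sza}.

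To pass from rigidity to operator norms, we label long paths by their barycenters. The idea of labeling paths by averages of their points, and of gaining one factor $\|f\|_2/\|\lambda(f)\|$ by fixing the label, is due to Ma, Tiwari and Yu \cite[Lemma~2.2]{MTY}. They count sequences of labels. We instead confine the label to a ball of radius $r/4$ at a cost independent of $r$, and then use induction on the scale.

The paper has four further sections. Section~\ref{sec:normed} collects facts on barycenters and proves a volume estimate for nowhere Euclidean norms. In Section~\ref{sec:rotations}, we establish the rigidity theorem. Section~\ref{sec:localization} contains the proof of Theorem~\ref{thm:localization}, and Section~\ref{sec:rd} those of Theorem~\ref{thm:rd} and Corollary~\ref{cor:examples}.


\section{Barycenters and Normed Spaces}\label{sec:normed}

Throughout, $X$ is as in Theorem~\ref{thm:rd}, and $B(p,r)$ denotes the closed ball of radius $r$ around $p$.

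\begin{Def}
A \emph{barycentric space} is a complete metric space $Y$ with symmetric maps $\bary_n \colon Y^n \to Y$, $n \geq 1$, such that $\bary_n(y,\ldots,y)=y$ and
$$d(\bary_n(y_1,\ldots,y_n),\bary_n(y_1',\ldots,y_n')) \leq \frac1n \sum_{i=1}^n d(y_i,y_i').$$
An \emph{automorphism} of $Y$ is a surjective isometry commuting with all $\bary_n$.
\end{Def}

By a construction going back to A.~Es-Sahib, H.~Heinich and A.~Navas, $X$ is a barycentric space in such a way that every isometry preserving $\sigma$ is an automorphism; see \cite[Theorem~2.1]{Des}. Balls in a barycentric space are closed under barycenters, and ultralimits of barycentric spaces are barycentric. Moreover, $\bary_2$ is a midpoint map, and dyadic subdivision yields geodesics satisfying \eqref{eq:conical}. We denote them by $\sigma_{yy'}$ as well.

\begin{Def}
A metric space $Y$ is \emph{asymptotic to $X$} if, for every finite $Y_0 \subset Y$ and every $\epsilon>0$, there are $r \geq 1/\epsilon$ and a map $\iota \colon Y_0 \to X$ with
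$$| r^{-1} d(\iota(y),\iota(y'))-d(y,y') | \leq \epsilon \quad \text{for all } y,y' \in Y_0.$$
Let $\mathcal{E}$ be the class of finite-dimensional normed spaces asymptotic to $X$.
\end{Def}

Being asymptotic to $X$ passes to subsets, rescalings and ultralimits. In particular, $\mathcal{E}$ is closed under Banach-Mazur limits.

We use the following theorem of Descombes \cite[Theorem~1.1]{Des}. Let $X$ be proper and cocompact with a conical geodesic bicombing. If the unit ball of a finite-dimensional normed space $E$ is a Gromov-Hausdorff limit of sets $r_j^{-1}S_j$ with $S_j \subset X$ and $r_j \to \infty$, then $E$ embeds isometrically into $X$.

Hence every $E \in \mathcal{E}$ embeds into $X$ and is nowhere Euclidean. Since the unit balls of $X$ are uniformly compact, the dimensions of the spaces in $\mathcal{E}$ are bounded.

The \emph{rank} of a seminorm is the codimension of its kernel. The point of the next lemma is that the estimate is linear in $Q(e,-e)$. In the Euclidean plane, only a quadratic estimate holds.

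\begin{Lem}\label{lem:linear}
There is some $c_0>0$ with the following property. Let $E \in \mathcal{E}$ have dimension $k \geq 1$ and unit ball $K$. Let $Q$ be a seminorm of rank at most $k$ on $E \times E$ with $Q(v,w) \leq \frac12\|v\|+\frac12\|w\|$, and put $K':=\{v : Q(v,v) \leq 1\}$. Then
$$c_0\, Q(e,-e)+\frac{\vol K}{\vol K'} \leq 1 \quad \text{for all } e \in K.$$
\end{Lem}

\begin{proof}
Identify $E$ with $\R^k$ so that $K$ is in John's position, and let $\nu$ be the outer unit normal of $\partial K$. We claim that there is some $c_1>0$, independent of $E$, such that
\begin{equation}\label{eq:tangency}
\int_{\partial K} |\langle Lx,\nu \rangle| \, d\HH^{k-1}(x) \geq c_1 \|L\| \vol K
\end{equation}
for all linear maps $L \colon E \to E$. The left side is the total variation of the derivative of $1_K$ along the vector field $x \mapsto Lx$. Thus, if the claim fails, compactness gives $E \in \mathcal{E}$ and $L \neq 0$ for which this derivative vanishes as a distribution. Then $e^{tL}$ is a non-trivial one-parameter group of isometries of $E$. It preserves an inner product and hence acts by rotations on some plane. The norm on this plane is Euclidean, a contradiction.

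Now, we have $K \subset K'$ and $Q(e,-e) \leq 1$. So, taking $c_0 \leq \frac12$, we may assume that $\vol K' \leq 2 \vol K$. Then $\|v\|':=Q(v,v)$ is a norm. As $Q$ has rank at most $k$, its kernel is a complement of the diagonal. Hence there is a linear map $L$ with
$$Q(v,w)=\tfrac12 \|(1+L)v+(1-L)w\|'.$$
Our assumption gives $(1 \pm L)K \subset K'$. So the support function $h'$ of $K'$ satisfies $h'(\nu(x)) \geq \langle x,\nu \rangle+|\langle Lx,\nu \rangle|$ for almost all $x \in \partial K$. By monotonicity of mixed volumes and \eqref{eq:tangency},
$$\vol K' \geq \frac1k \int_{\partial K} h'(\nu) \, d\HH^{k-1} \geq \Big(1+\frac{c_1}{k}\|L\|\Big) \vol K.$$
Therefore $1-\vol K/\vol K' \geq \frac{c_1}{2k}\|L\|$. Since $Q(e,-e)=\|Le\|' \leq \|L\|$ and $k$ is bounded, the lemma follows.
\end{proof}


\section{Isometries with Bounded Orbits}\label{sec:rotations}

The goal of this section is the following result.

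\begin{Thm}\label{thm:rotations}
There is a constant $C_0$, depending only on $X$, such that the following holds. If $g$ is an automorphism of a bounded barycentric space $Y$ which is asymptotic to $X$, then
$$d(y,g^ny) \leq C_0 \, d(y,gy) \quad \text{for all } y \in Y \text{ and } n \in \Z.$$
\end{Thm}

Let us recall the tools we need from \cite{Kir,AK1,AK2}. A Lipschitz map $F$ from an open subset of $\R^n$ to a complete metric space $Y$ has, at almost every point $z$, a \emph{metric differential}. This is a seminorm $\md F(z)$ with
$$d(F(u),F(v))=\md F(z)(u-v)+o(|u-z|+|v-z|).$$
If $Y$ is asymptotic to $X$, the associated normed space belongs to $\mathcal{E}$. The Jacobian $JF(z)$ is the volume of the Euclidean unit ball divided by that of the unit ball of $\md F(z)$. It depends continuously on the seminorm. Up to a null set, $\{JF>0\}$ is a countable union of Borel sets on which $F$ is injective.

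For a closed ball $B \subset \R^k$, a Lipschitz map $F \colon B \to Y$ and $w \in L^1(B)$, the rectifiable current $F_\#[w]$ is given by
$$F_\#[w](f,\pi_1,\ldots,\pi_k)=\int_B w \,(f \circ F) \det D(\pi \circ F).$$
If $T$ is a rectifiable $k$-current with multiplicity $\theta$, we put $\mu_T:=|\theta|\HH^k$ and $\mathbf{V}(T):=\mu_T(Y)$. Then $\mathbf{V}$ is a norm, and $\mu_T$ agrees with the mass measure $\|T\|$ up to factors depending only on $k$ \cite[Section~9]{AK2}. By the area formula,
\begin{equation}\label{eq:area}
\mathbf{V}(F_\#[w]) \leq \int_B |w| \, JF, \qquad \mathbf{V}(\psi_\#T) \leq \int J\psi \, d\mu_T,
\end{equation}
where $\psi \colon Y \to Y$ is Lipschitz and $J\psi$ is its tangential Jacobian. The first inequality is an equality if $F$ is injective on $\{w \neq 0\}$.

\begin{Lem}\label{lem:top}
Let $U$ be an open subset of a barycentric space. Suppose that all Lipschitz maps from open subsets of Euclidean spaces into $U$ have metric differentials of rank at most $k$ almost everywhere. Let $B \subset \R^k$ be a closed ball.
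\begin{enumerate}[(i)]
\item If $H \colon B \times [0,1] \to U$ is Lipschitz and $w$ is a Lipschitz function on $B$ vanishing near $\partial B$, then
$$(H_{1\#}[w]-H_{0\#}[w])(f,\pi)=\pm \int_{B \times [0,1]} (f \circ H)\, dw \wedge \bigwedge_{i=1}^k d(\pi_i \circ H).$$
\item If uniformly Lipschitz maps $F_j \colon B \to U$ converge uniformly to $F \colon B \to U$, then $\int_D JF \leq \liminf_j \int_D JF_j$ for every Borel set $D \subset B$.
\end{enumerate}
\end{Lem}

\begin{proof}
Apply Stokes' theorem to the form $w\,(f \circ H) \bigwedge_i d(\pi_i \circ H)$. Almost everywhere, the $k+1$ covectors $d(f \circ H)$, $d(\pi_i \circ H)$ vanish on the non-trivial kernel of $\md H$. Hence their product is zero, and (i) follows.

For (ii), apply (i) to $H(z,s)=\sigma_{F(z)F_j(z)}(s)$, which has values in $U$ for large $j$. For $w$ as in (i), we get
$$\mathbf{V}(F_{j\#}[w]-F_\#[w]) \leq C \sup_{B} d(F,F_j) \int_B |\nabla w| \to 0.$$
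By density and \eqref{eq:area}, the left side tends to zero for every $w \in L^1(B)$. So, if $F$ is injective on $D$, then
$$\int_D JF=\mathbf{V}(F_\#[1_D])=\lim_j \mathbf{V}(F_{j\#}[1_D]) \leq \liminf_j \int_D JF_j.$$
In general, decompose almost all of $D \cap \{JF>0\}$ into countably many such sets.
\end{proof}

\begin{Prop}\label{prop:flow}
Let $Y$ be a barycentric space which is asymptotic to $X$. Let $(\phi_t)_{t \in \R}$ be a one-parameter group of automorphisms of $Y$ with $d(y,\phi_ty) \leq |t|$ for all $y$ and $t$. Then $t \mapsto d(p,\phi_ty)$ is convex for all $p,y \in Y$.
\end{Prop}

\begin{proof}
For $t \geq 0$, define
$$\psi_t(y):=\bary_2(\phi_ty,\phi_{-t}y), \qquad a_t(y):=d(y,\psi_t(y)) \leq t.$$
The maps $\psi_t$ are $1$-Lipschitz. The function $u(s)=d(p,\phi_sy)$ satisfies
$$u(s+t)+u(s-t)-2u(s) \geq -2a_t(y)$$
for all $s$. Hence it is convex, provided that
\begin{equation}\label{eq:straight}
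\liminf_{t \to 0} a_t(y)/t^2=0.
\end{equation}
Convexity is preserved under limits. So it is enough to find a point satisfying \eqref{eq:straight} in each non-empty open set $U \subset Y$. We may assume that $Y$ is not a point.

\smallskip
\emph{Step 1: a current of top dimension.} Let $k$ be the largest rank attained on a set of positive measure by the metric differential of a Lipschitz map into $U$. It is finite since the dimensions in $\mathcal{E}$ are bounded, and $k \geq 1$ since $Y$ is geodesic. Restricting such a map to a suitable affine $k$-plane, we get an open set $\Omega \subset \R^k$ and a Lipschitz map $F \colon \Omega \to U$ with $JF>0$ on a set of positive measure.

By the equality case of \eqref{eq:area}, some current $F_\#[w]$ is non-zero. Indicator functions of balls span a dense subspace of $L^1$, so there is a closed ball $B \subset \Omega$ with $S:=F_\#[1_B] \neq 0$. Put $\mu:=\mu_S$. From now on, $t$ is so small that all maps and homotopies below take values in $U$.

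\smallskip
\emph{Step 2: displacement forces a loss of volume.} We show that, for each such $t$,
\begin{equation}\label{eq:pointwise}
c_0\, a_t(y) \leq \int_0^t \big(1-J\psi_s(y)\big) \, ds \quad \text{for $\mu$-almost all } y.
\end{equation}
Let $P(z,s):=\phi_sF(z)$. Since $\phi_s$ is an isometry, $N_z:=\md P(z,s)$ does not depend on $s$. For almost every $z$ with $JF(z)>0$, it has rank $k$. The normed space $E_z:=\R^{k+1}/\ker N_z$ can then be identified with $(\R^k,\md F(z))$, and the class $e \in E_z$ of $(0,1)$ has norm at most one.

Put $M(\zeta,\zeta'):=\bary_2(P(\zeta),P(\zeta'))$. For small $h \in \R^{k+1}$, let
$$\Psi^h_s(z):=M\big((z,s),(z,-s)+h\big).$$
By Fubini's theorem, for almost every $h$ and almost all $(z,s)$, the map $M$ has a metric differential $Q^h_{z,s}$ of rank at most $k$ at the point $((z,s),(z,-s)+h)$. Moreover,
$$Q^h_{z,s}(v,w) \leq \tfrac12 N_z(v)+\tfrac12 N_{z+h'}(w),$$
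where $h'$ is the $\R^k$-component of $h$. By continuity of translations in $L^1$, we can choose a sequence of such $h_j \to 0$ with $N_{z+h_j'} \to N_z$ for almost all $z$.

For almost all $(z,s)$ with $JF(z)>0$, every accumulation point of the seminorms $Q^{h_j}_{z,s}$ descends to a seminorm on $E_z \times E_z$ to which Lemma~\ref{lem:linear} applies. Writing $|\partial_s\Psi^{h}_s(z)|$ for the speed of $s \mapsto \Psi^h_s(z)$, we obtain
$$\limsup_j \Big( c_0 \, |\partial_s \Psi^{h_j}_s(z)| \, JF(z)+J\Psi^{h_j}_s(z) \Big) \leq JF(z).$$
All terms are uniformly bounded. Integrate over $D \times [0,t]$, where $D \subset B \cap \{JF>0\}$ is a Borel set. As $\Psi^{h_j}_s \to \psi_s \circ F$ uniformly, Fatou's lemma and Lemma~\ref{lem:top}(ii) give
$$c_0 \int_D (a_t \circ F)\, JF+\int_0^t \int_D J(\psi_s \circ F) \, ds \leq t \int_D JF.$$
Now $D$ is arbitrary, and $J(\psi_s \circ F)=(J\psi_s \circ F)\,JF$ almost everywhere. Furthermore, $F$ maps null sets and the set $\{JF=0\}$ to $\HH^k$-null sets. This proves \eqref{eq:pointwise}.

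\smallskip
\emph{Step 3: the loss of volume is a boundary term.} The compact set $F(\partial B)$ is $\HH^k$-null. Hence there is a point $y_0$ in the support of $\mu$ and some $\rho$ with $0<\rho<d(y_0,F(\partial B))$. Let $\chi:=\max(0,\rho-d(y_0,\cdot))$, $w:=\chi^2 \circ F$ and $T:=F_\#[w]$, so that $\mu_T=\chi^2\mu$.

The maps $\eta_s(y):=\sigma_{y\,\psi_t(y)}(s)$ are $1$-Lipschitz, and $s \mapsto \eta_s(y)$ has speed $a_t(y)$. We apply Lemma~\ref{lem:top}(i) to $H(z,s)=\eta_s(F(z))$ and expand the determinant along the derivatives in $s$. This expresses $(\psi_{t\#}T-T)(f,\pi)$ as
$$\sum_{i=1}^k \pm \int_0^1 S\big( 2\chi \, (f \circ \eta_s) \, \partial_s(\pi_i \circ \eta_s),\ \chi,\ (\pi_j \circ \eta_s)_{j \neq i} \big) \, ds.$$
If the $\pi_i$ are $1$-Lipschitz, its absolute value is at most $2k \int_0^1 \int \chi\, |f \circ \eta_s|\, a_t \, d\|S\| \, ds$. Therefore $\psi_{t\#}T-T$ has mass at most $2k\int \chi a_t \, d\|S\|$. By \eqref{eq:area}, we get
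\begin{equation}\label{eq:boundary}
\int \chi^2 (1-J\psi_t) \, d\mu \leq \mathbf{V}(T)-\mathbf{V}(\psi_{t\#}T) \leq C \int \chi\, a_t \, d\mu.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Let $I(t):=\sup_{s \leq t} \int \chi^2 a_s \, d\mu$. By \eqref{eq:pointwise}, \eqref{eq:boundary}, the Cauchy-Schwarz inequality and $a_s \leq s$, we have
$$I(t) \leq C' \int_0^t \int \chi\, a_s \, d\mu \, ds \leq C'' \, t^{3/2} I(t)^{1/2}.$$
Hence $I(t)=O(t^3)$. By Fatou's lemma, \eqref{eq:straight} holds for $\mu$-almost all $y$ with $\chi(y)>0$. These points form a set of positive measure, and $\mu$ is concentrated on $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rotations}]
Put $\delta(y):=d(y,gy)$ and $y^{(n)}:=\bary_n(y,gy,\ldots,g^{n-1}y)$. Using the symmetry of $\bary_n$, we have
\begin{equation}\label{eq:average}
d(y,y^{(n)}) \leq n\,\delta(y), \qquad \delta(y^{(n)}) \leq \frac{d(y,g^ny)}{n}.
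\end{equation}
In particular, $\inf \delta=0$ because $Y$ is bounded.

We claim that there is some $M$, depending only on $X$, such that every $y$ lies within distance $M\delta(y)$ of a point $y'$ with $\delta(y') \leq \delta(y)/10$. By iteration, this gives a fixed point of $g$ within distance $\frac{10}{9}M\delta(y)$ of $y$, and the theorem follows with $C_0=3M$.

Suppose that the claim fails for a given integer $M \geq 1$ and some $Y$, $g$ and $y_0$. Then $\delta(y_0)>0$. Let $\delta_i:=10^{-i}\delta(y_0)$ and $Y_i:=\{\delta \leq \delta_i\}$. These sets are non-empty, closed, $g$-invariant and closed under barycenters. Inductively, put $\rho_i:=d(y_i,Y_{i+1})$ and choose $y_{i+1} \in Y_{i+1}$ with $d(y_i,y_{i+1}) \leq 2\rho_i$.

We have $\rho_0 \geq M\delta_0$. As $Y$ is bounded, there is a first index $i$ with $\rho_{i+1} \leq 2\rho_i$. Then $\rho_i \geq \rho_0$ and so $\tau:=\rho_i/\delta_i \geq M$. For $1 \leq n<\tau$, the point $y_i^{(n)}$ is not in $Y_{i+1}$, and \eqref{eq:average} yields
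$$d(y_i,g^ny_i) \geq n\delta_i/10.$$
On the other hand, $d(y_i,y_{i+2}) \leq 6\rho_i$. Hence, for all $n \geq 0$,
$$d(y_i,g^ny_i) \leq 12\rho_i+n\delta_i/100.$$

If the claim fails for all $M$, take an ultralimit $(Y_\infty,y)$ of the pointed spaces $(\rho_i^{-1}Y_i,y_i)$ as $M \to \infty$. It is a barycentric space asymptotic to $X$. The limits $\phi_t$ of the maps $g^{\lfloor t\tau \rfloor}$ form a one-parameter group of automorphisms, and $\phi_t$ moves each point by at most $|t|$. The function $u(t)=d(y,\phi_ty)$ satisfies
$$u(0)=0, \qquad u(\tfrac12) \geq \tfrac1{20}, \qquad u(t) \leq 12+\tfrac{t}{100} \quad \text{for } t \geq 0.$$
So it is not convex, which contradicts Proposition~\ref{prop:flow}.
\end{proof}


\section{Localization of Operator Norms}\label{sec:localization}

We now fix some constants which depend only on $X$. Let $b:=2C_0+4$. Choose an integer $j_0 \geq 1$ such that $\epsilon:=2^{-j_0-1}$ satisfies $(2b+1)\epsilon \leq \frac14$. Then choose an integer $n \geq 2$ with $4bC_0/n<\epsilon$, and put $\ell:=2n$.

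We first restate Theorem~\ref{thm:rotations} for finite sequences in $X$.

\begin{Lem}\label{lem:finite}
There are integers $k \geq 2n$ and $q$ such that, for all $r \geq k$ and every ball $Z \subset X$ of radius $2br$, there is a coloring of $Z^{2k}$ with $q$ colors with the following property. Suppose that $y_{-k},\ldots,y_k \in Z$ satisfy $d(y_i,y_{i+1}) \leq 2r$, and that $(y_{-k},\ldots,y_{k-1})$ and $(y_{-k+1},\ldots,y_k)$ have the same color. Then the points $m_i:=\bary_n(y_{i+1},\ldots,y_{i+n})$ satisfy
\begin{equation}\label{eq:good}
d(m_{-n},m_0) \leq \epsilon r, \quad d(m_0,m_n) \leq \epsilon r, \quad \max_{0 \leq i \leq n} d(y_i,m_0) \leq (b-3)r.
\end{equation}
\end{Lem}

\begin{proof}
A \emph{term} is a formal expression built from variables $\xi_i$, $i \in \Z$, and the symbols $\bary_j$, $j \geq 1$. For a term $\alpha$, let $\alpha^+$ be obtained by replacing each $\xi_i$ with $\xi_{i+1}$. Exhaust the countable set of terms by finite sets $W_1 \subset W_2 \subset \cdots$ such that $W_k$ only involves $\xi_{-k},\ldots,\xi_{k-1}$. Color $y \in Z^{2k}$ by the list of integers
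$$\lfloor k\, d(\alpha(y),\beta(y))/r \rfloor, \qquad \alpha,\beta \in W_k.$$
The number $q$ of colors is bounded in terms of $k$ and $b$. If the two tuples in the statement have the same color, then
\begin{equation}\label{eq:shift}
|d(\alpha(y),\beta(y))-d(\alpha^+(y),\beta^+(y))| \leq r/k \quad \text{for all } \alpha,\beta \in W_k.
\end{equation}

Suppose that for every $k \geq 2n$ there is a counterexample, with some $r=r_k \geq k$. In an ultralimit of the spaces $(r_k^{-1}X,y_0)$, every term has a value. The closure $Y$ of the set of these values is a barycentric space of diameter at most $4b$ which is asymptotic to $X$. By \eqref{eq:shift}, the bijection $\alpha \mapsto \alpha^+$ induces an automorphism $g$ of $Y$.

In $Y$, we have $gy_i=y_{i+1}$, $gm_i=m_{i+1}$, $d(y_0,y_1) \leq 2$ and $d(m_0,m_1) \leq 4b/n$. Theorem~\ref{thm:rotations} gives $d(m_0,m_{\pm n})<\epsilon$. It also gives $d(y_i,y_j) \leq 2C_0$ for all $i,j$, and hence $d(y_i,m_0) \leq 2C_0<b-3$. So \eqref{eq:good} holds for some of our counterexamples, a contradiction.
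\end{proof}

Next, we show that the coincidence of colors required above has a definite probability along any reversible Markov chain. For independent variables, statements of this kind appear in the work of N.~Alon and O.~N.~Feldheim \cite{AF}. The device of passing from colors to sets of colors is familiar from \cite{Lin}.

\begin{Lem}\label{lem:window}
For all $k,q \geq 1$, there is some $\theta(k,q)>0$ such that, for every stationary reversible Markov chain $(v_i)_{i \in \Z}$ on a finite set $V$ and every coloring $\kappa$ of $V^k$ with $q$ colors,
$$\PP\big( \kappa(v_0,v_2,\ldots,v_{2k-2})=\kappa(v_2,v_4,\ldots,v_{2k}) \big) \geq \theta(k,q).$$
\end{Lem}

\begin{proof}
Given $v_1$, the variables $v_0$ and $v_2$ are independent and have the same law. Hence we can take $\theta(1,q)=1/q$.

Now let $\kappa$ be a coloring of $V^{k+1}$. Put $\theta:=\theta(k,2^q)$ and $\eta:=\theta/(2q)$. Let $u_i \in V^k$ and $w_i \in V^{k+1}$ be the initial segments of $(v_{2i},v_{2i+2},\ldots)$. We color $u \in V^k$ by the set
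$$S(u):=\{ a : \PP(\kappa(w_0)=a \mid u_0=u) \geq \eta \}.$$
By induction, $\PP(S(u_0)=S(u_1)) \geq \theta$. Also, $\PP(\kappa(w_0) \notin S(u_0)) \leq q\eta=\theta/2$. So the event $\kappa(w_0) \in S(u_1)$, which is determined by $w_0$, has probability at least $\theta/2$. On this event, the Markov property gives $\PP(\kappa(w_1)=\kappa(w_0) \mid w_0) \geq \eta$. Therefore $\theta(k+1,q)=\eta\theta/2$ works.
\end{proof}

\begin{Def}
A \emph{kernel of range $r$} consists of a finite set $V$, a map $F \colon V \to X$ and a symmetric non-negative matrix $A$ indexed by $V$, such that $A(v,v')=0$ whenever $d(F(v),F(v'))>r$. We write $\|A\|_R$ for the maximal operator norm of the restriction of $A$ to a set $F^{-1}(B(p,R))$, $p \in X$.
\end{Def}

For $r \geq 1$, let $u(r) \geq 0$ be the least number such that
$$\|A\|_{2br} \leq e^{u(r)} \|A\|_{(b-1)r}$$
for all kernels of range $r$, and put $U(r):=\sup_{1 \leq s \leq r} u(s)$.

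Observe that $U(r)$ is finite. Indeed, for $1 \leq s \leq r$, consider the balls of radius $s+1 \leq (b-1)s$ around the points of a maximal $1$-separated subset of $X$. Any two points at distance at most $s$ lie in one of them. As $X$ is proper and cocompact, the multiplicity of this cover is at most some $\nu$ depending only on $r$. Testing on non-negative vectors, we get $\|A\| \leq \nu\|A\|_{s+1}$ for all kernels of range $s$.

\begin{Lem}\label{lem:telescope}
For every kernel $A$ of range $s \geq 1$ and every $j \geq 0$, we have
$$\|A\|_{2^{j+1}bs} \leq e^{2U(2^js)} \|A\|_{bs}.$$
\end{Lem}

\begin{proof}
Let $N=2^i$ and let $A'$ be the restriction of $A$ to a ball of radius $2bNs$. Then $(A')^N$ has range $Ns$. A path of $N$ steps starting in a ball of radius $(b-1)Ns$ stays in the concentric ball of radius $bNs$. Hence
$$\|A'\|^N=\|(A')^N\|_{2bNs} \leq e^{u(Ns)}\|(A')^N\|_{(b-1)Ns} \leq e^{u(Ns)} \|A\|_{bNs}^N.$$
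So $\|A\|_{2bNs} \leq e^{u(Ns)/N}\|A\|_{bNs}$. Now combine these inequalities for $i=0,\ldots,j$.
\end{proof}

Given a kernel, we define the \emph{weight} and the \emph{label} of a path $\gamma=(v_0,\ldots,v_\ell)$ in $V$ by
$$A(\gamma):=\prod_{i=1}^{\ell} A(v_{i-1},v_i), \qquad m(\gamma):=\bary_n(F(v_2),F(v_4),\ldots,F(v_\ell)).$$
For a kernel of range $r$ and $p \in X$, let $T_p(v,v')$ be the total weight of all such paths from $v$ to $v'$ that satisfy
$$m(\gamma) \in B(p,r/4) \quad \text{and} \quad F(v_i) \in B(p,(b-1)r) \text{ for all } i.$$

\begin{Prop}\label{prop:label}
There are $r_0 \geq 1$ and $\theta>0$ such that the following holds. If $A$ is a kernel of range $r \geq r_0$ and $F(V)$ lies in a ball of radius $2br$, then there is some $p \in X$ with
$$\|T_p\| \geq \theta \, e^{-2U(r)} \|A\|^\ell.$$
\end{Prop}

\begin{proof}
Take $k,q$ from Lemma~\ref{lem:finite}, and put $r_0:=\max(k,2^{j_0})$ and $\theta:=\theta(2k,q)$. We may assume that $A \neq 0$. Let $\xi \geq 0$ be a unit vector with $A\xi=\|A\|\xi$. On the support of $\xi$, the transition probabilities
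$$\frac{A(v,v')\,\xi(v')}{\|A\|\,\xi(v)}$$
define a stationary reversible Markov chain $(v_i)_{i \in \Z}$ with distribution $\xi^2$. A given path $\gamma=(v_0,\ldots,v_\ell)$ has probability $\xi(v_0)A(\gamma)\xi(v_\ell)/\|A\|^\ell$.

By Lemmas~\ref{lem:finite} and~\ref{lem:window}, the points $y_i:=F(v_{2i})$ satisfy \eqref{eq:good} with probability at least $\theta$. Here $m_0=m(\gamma)$, the point $m_{-n}$ depends only on $(v_i)_{i \leq 0}$, and $m_n$ depends only on $(v_i)_{i \geq \ell}$.

For each state $v$, choose a point $c(v)$ according to the law of $m_{-n}$ given $v_0=v$, and a point $c'(v)$ according to the law of $m_n$ given $v_\ell=v$. We make these choices independently of each other and of the chain. By the Markov property, $(c(v_0),\gamma,c'(v_\ell))$ has the same law as $(m_{-n},\gamma,m_n)$. So we can fix the maps $c,c'$ such that, with probability at least $\theta$,
\begin{equation}\label{eq:admissible}
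c(v_0),c'(v_\ell) \in B(m(\gamma),\epsilon r) \quad \text{and} \quad \max_{0 \leq i \leq \ell} d(F(v_i),m(\gamma)) \leq (b-2)r.
\end{equation}

Let $T(v,v')$ be the total weight of the paths from $v$ to $v'$ in the support of $\xi$ that satisfy \eqref{eq:admissible}. Then $\|T\| \geq \langle \xi,T\xi \rangle \geq \theta\|A\|^\ell$. Consider the matrix
$$\hat{T}:=\begin{pmatrix} 0 & T \\ T^{\ast} & 0 \end{pmatrix}$$
on two copies of the support of $\xi$, mapped to $X$ by $c$ and $c'$, respectively. This is a kernel of range $s:=2\epsilon r=2^{-j_0}r \geq 1$, and it lies in a ball of radius $2br=2^{j_0+1}bs$. By Lemma~\ref{lem:telescope}, its restriction to some ball $B(p,bs)$ has norm at least $e^{-2U(r)}\|T\|$.

Every path contributing to this restriction has its label within distance $(2b+1)\epsilon r \leq r/4$ of $p$. By \eqref{eq:admissible}, it therefore contributes to $T_p$, and the proposition follows.
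\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:localization}]
The entries of $T_p$ are bounded by those of the $\ell$-th power of the restriction of $A$ to $B(p,(b-1)r)$. Hence $\|T_p\| \leq \|A\|_{(b-1)r}^\ell$. For $r \geq r_0$, Proposition~\ref{prop:label} thus gives
$$\ell\, u(r) \leq \log(1/\theta)+2U(r).$$
Since $\ell \geq 4$, it follows that $U(r) \leq U(r_0)+\log(1/\theta)+\frac12U(r)$. As $U(r)$ is finite, we conclude that
\begin{equation}\label{eq:bounded}
U_\infty:=\sup_{r \geq 1} u(r)<\infty.
\end{equation}
Now Lemma~\ref{lem:telescope}, with $j$ large, shows that $\|A\| \leq e^{2U_\infty}\|A\|_{br}$ for every kernel of range $r \geq 1$.
\end{proof}


\section{Rapid Decay}\label{sec:rd}

Let $G$ act on $X$ as in Theorem~\ref{thm:rd}. Let $\Lambda(r)$ be the supremum of $\|\lambda(f)\|/\|f\|_2$ over all $p \in X$ and all non-zero functions $f \geq 0$ supported in $G_r(p)$ with $f(g^{-1})=f(g)$. It is finite by uniform properness, as $\|\lambda(f)\| \leq \|f\|_1$.

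\begin{Lem}\label{lem:coefficients}
For every non-negative unit vector $\xi \in \ell^2(G)$ and all $p \in X$, we have
$$\sum_{s \in G_r(p)} \langle \lambda(s)\xi,\xi \rangle^2 \leq \Lambda(r)^2.$$
\end{Lem}

\begin{proof}
The restriction $f$ of $s \mapsto \langle \lambda(s)\xi,\xi \rangle$ to $G_r(p)$ is symmetric and non-negative. It satisfies $\|f\|_2^2=\langle \lambda(f)\xi,\xi \rangle \leq \Lambda(r)\|f\|_2$.
\end{proof}

Let $f \geq 0$ be symmetric and supported in $G_r(o)$ for some $o \in X$. For every finite set $V \subset G$, we get a kernel of range $r$ by setting $F(x):=xo$ and $A(x,y):=f(x^{-1}y)$. The supremum of the norms of these kernels is $\|\lambda(f)\|$. The following lemma is a version of \cite[Lemma~2.2]{MTY} in which the label may vary in a large ball.

\begin{Lem}\label{lem:upper}
For such a kernel and every $p \in X$, we have
$$\|T_p\| \leq \Lambda(r/2) \, \|\lambda(f)\|^{\ell-1}\|f\|_2.$$
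\end{Lem}

\begin{proof}
Weights and labels are defined for all paths of $\ell$ steps in $G$. Left translations preserve weights, and $m(x\gamma)=x\,m(\gamma)$. The paths from $1$ to $h$ have total weight $f^{\ast \ell}(h)$.

Let $\xi,\zeta$ be non-negative unit vectors supported in $V$. For a path $\gamma$ from $1$ to $h$, put
$$\Phi(\gamma):=\sum_{x \,:\, x\,m(\gamma) \in B(p,r/4)} \xi(x)\,\zeta(xh).$$
For each $h$ in the support of $f^{\ast\ell}$, let $\gamma_h$ maximize $\Phi$ among the finitely many paths of positive weight from $1$ to $h$. Then
$$\langle \xi,T_p\zeta \rangle \leq \sum_h f^{\ast\ell}(h)\,\Phi(\gamma_h) \leq \|f^{\ast\ell}\|_2 \Big( \sum_h \Phi(\gamma_h)^2 \Big)^{1/2}.$$
If $x$ and $x'$ both map $m(\gamma_h)$ into $B(p,r/4)$, then $s=x'x^{-1}$ lies in $G_{r/2}(p)$. Hence
\begin{align*}
\sum_h \Phi(\gamma_h)^2 &\leq \sum_{s \in G_{r/2}(p)} \ \sum_{x,h \in G} \xi(x)\,\xi(sx)\,\zeta(xh)\,\zeta(sxh) \\
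&= \sum_{s \in G_{r/2}(p)} \langle \lambda(s)\xi,\xi \rangle \langle \lambda(s)\zeta,\zeta \rangle \leq \Lambda(r/2)^2,
\end{align*}
by the Cauchy-Schwarz inequality and Lemma~\ref{lem:coefficients}. Finally, we have $\|f^{\ast\ell}\|_2 \leq \|\lambda(f)\|^{\ell-1}\|f\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rd}]
Let $r \geq r_0$, let $o \in X$ be arbitrary and let $f \neq 0$ be as above. Choose $V$ with $\|A\| \geq \frac12\|\lambda(f)\|$. By Lemma~\ref{lem:telescope} and \eqref{eq:bounded}, we can shrink $V$ so that $F(V)$ lies in a ball of radius $br$ and $\|A\| \geq \frac12e^{-2U_\infty}\|\lambda(f)\|$. Proposition~\ref{prop:label} and Lemma~\ref{lem:upper} then give some $p$ with
$$c\,\|\lambda(f)\|^\ell \leq \|T_p\| \leq \Lambda(r/2)\,\|\lambda(f)\|^{\ell-1}\|f\|_2,$$
where $c:=2^{-\ell}\theta e^{-2(\ell+1)U_\infty}$ depends only on $X$. Therefore
$$\Lambda(r) \leq c^{-1}\Lambda(r/2) \quad \text{for all } r \geq r_0.$$
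By iteration, $\Lambda(r) \leq C(1+r)^D$ with $D=\log_2(1/c)$.

An arbitrary $f$ supported in $G_r(o)$ is dominated by the symmetric function $g \mapsto |f(g)|+|f(g^{-1})|$, and so $\|\lambda(f)\| \leq 2\Lambda(r)\|f\|_2$. Finally, a proper and cocompact action is uniformly proper, the group is then finitely generated, and $d(o,go)$ is at most a constant times the word length of $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(i) Suppose that $X$ contains a Euclidean plane. By Baire's theorem, one of the countably many sets meets some disk of this plane in a dense subset. Hence the disk embeds isometrically into a finite-dimensional, nowhere Euclidean normed space. The derivative of this embedding at a point of differentiability is a linear isometric embedding of the Euclidean plane, which is impossible. So Theorem~\ref{thm:rd} applies.

(ii) An injective metric space has a conical geodesic bicombing which is preserved by all isometries \cite[Proposition~3.8]{Lan}. It remains to see that a proper injective space contains no Euclidean plane. Otherwise, fix a point $o$ in such a plane. Given $N$, let $p_1,\ldots,p_{2N}$ be the vertices of a regular $2N$-gon with center $o$ and circumradius $R$. We take $R \geq 1$ so large that non-antipodal vertices are at distance at most $2R-2$. For each $e \in \{-1,1\}^N$, the balls
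$$B(o,1), \qquad B(p_i,R+e_i), \qquad B(p_{i+N},R-e_i), \qquad i=1,\ldots,N,$$
intersect pairwise. By hyperconvexity, they have a common point $z_e$. Necessarily $d(p_i,z_e)=R+e_i$, so the $2^N$ points $z_e \in B(o,1)$ are $2$-separated. For large $N$, this contradicts properness.

(iii) By a theorem of T.~Haettel \cite{Hae}, the space $X$ of all norms on $\R^N$ carries a proper injective metric for which $\mathrm{GL}(N,\R)$ acts cocompactly by isometries. It contains the symmetric space $\mathcal{P}=\mathrm{GL}(N,\R)/\mathrm{O}(N)$, with an invariant Finsler metric, as a cobounded subset.

Let $G$ be a cocompact lattice in the semisimple group $H$, acting on $X$ through the adjoint representation. A Cartan involution provides a totally geodesic $H$-orbit $Z \subset \mathcal{P}$, on which $G$ acts properly and cocompactly. For the Riemannian metric, the nearest point projection $\mathcal{P} \to Z$ is equivariant and $1$-Lipschitz. Hence the action of $G$ on $\mathcal{P}$ is uniformly proper, and so is the action on $X$. By the proof of (ii), Theorem~\ref{thm:rd} applies. As before, rapid decay for $d(o,go)$ implies rapid decay for the word length.
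\end{proof}


\end{document}
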